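# Finding analytically sparse vectors within a factor $d^{1/9+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barak, Kelner and Steurer gave a polynomial-time $O(d^{1/3})$-approximation for finding an $L_4/L_2$-sparse vector in a $d$-dimensional subspace, assuming the subspace almost contains a sparse Boolean vector. We improve the factor to $O(d^{1/9+\varepsilon})$ and remove the assumption. Equivalently, we approximate the $2\to4$ norm of any matrix with $d$ columns within $O(d^{1/36+\varepsilon})$, where the best previous factor was $d^{1/8}$. We also improve the known factors for all even $2\to q$ norms with $q\ge4$, and for maximizing polynomials with nonnegative coefficients over the sphere.

## 1. Introduction

For nonzero $v\in\mathbb R^n$, let $s(v)=\mathbb E_i v_i^4/(\mathbb E_i v_i^2)^2$. The indicator of a set of measure $\mu$ has $s=1/\mu$.

### Previous results

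* **Sparse vectors.** Let $\Pi$ project onto a $d$-dimensional subspace $W$. Suppose a $0/1$ vector $f$ of measure $\mu$ has $\|\Pi f\|_2^2\ge(1-\varepsilon_0)\|f\|_2^2$, for a small absolute constant $\varepsilon_0$. Barak, Kelner and Steurer [BKS, Theorems 1.5 and 4.1] find $v\in W$ with $s(v)=\Omega(1/(\mu d^{1/3}))$ in polynomial time. They call improving this their most important open question concerning small-set expansion. To my knowledge the exponent has not been improved, and [HT] still uses it as the benchmark.
* **Matrix norms.** For even $q$, Hopkins and Tiegel [HT] approximate $\|A\|_{2\to q}=\max_{z\neq0}\|Az\|_q/\|z\|_2$, for $A\in\mathbb R^{n\times d}$, within $d^{1/4-1/(2q)}$. This improves on [GMU] and gives a factor $d^{1/2}$ for $s$ with no Boolean assumption. Much better factors are known in subexponential time [JWX].
* **Nonnegative polynomials.** For degree-$t$ forms in $d$ variables with nonnegative coefficients, [BKS] gives an additive approximation in quasipolynomial time. The best polynomial-time multiplicative factor I know of is $O(d^{(t-2)/4})$, due to Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani [BGGLT].

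### New results

Fix $\varepsilon>0$. All algorithms are deterministic and run in polynomial time. We count real arithmetic operations and treat the singular value decomposition as a polynomial-time primitive. Implied constants and running-time exponents depend on $\varepsilon$ and the other fixed parameters.

**Theorem 1.** Given any $d$-dimensional subspace $W\subseteq\mathbb R^n$, one can find $v\in W$ with
$$s(v)\ge\Omega(d^{-1/9-\varepsilon})\max_{0\ne w\in W}s(w).$$
In particular, suppose a nonzero real vector $f$ with at most $\mu n$ nonzero entries has $\|\Pi f\|_2^2\ge\tau\|f\|_2^2$ for some $\tau>0$. Then $s(v)=\Omega\big(\tau^2/(\mu d^{1/9+\varepsilon})\big)$.

For $t\ge4$ define
$$\alpha_t=\frac{t(t-1)(t-2)-12}{12(t-1)^2}.$$
Thus $\alpha_4=1/9$, $\alpha_5=1/4$, $\alpha_6=9/25$, and always $\alpha_t<t/12$.

**Theorem 2.** For fixed even $q\ge4$, given $A\in\mathbb R^{n\times d}$, one can find a unit vector $z$ with $\|Az\|_q\ge\Omega(d^{-\alpha_q/q-\varepsilon})\|A\|_{2\to q}$.

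**Theorem 3.** For fixed $t\ge 4$, a degree-$t$ form in $d$ variables with nonnegative coefficients can be maximized over the unit sphere within a factor $O(d^{\alpha_t+\varepsilon})$. For $t=3$ the factor is $O(d^{1/18+\varepsilon})$.

| Problem | Previous exponent of $d$ | New exponent, up to $+\varepsilon$ |
|---|---|---|
| Sparse vector, Boolean promise | $1/3$ [BKS] | $1/9$ |
| Sparse vector, no promise | $1/2$ [HT] | $1/9$ |
| $2\to4$ norm | $1/8$ [HT] | $1/36$ |
| $2\to q$ norm, even $q\ge6$ | $1/4-1/(2q)$ [HT] | $\alpha_q/q<1/12$ |
| Nonnegative cubic | $1/4$ [BGGLT] | $1/18$ |
| Nonnegative quartic | $1/2$ [BGGLT] | $1/9$ |

Corollary 12 gives the corresponding improvement for small-set expansion. The running-time exponents are large, and we do not claim sum-of-squares certificates. Theorem 3 is incomparable with the additive guarantee of [BKS]. Whether a factor $d^{\varepsilon}$ is achievable remains open.

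### The method

Let $x$ maximize a quartic form $T$, with value $K$. We search for good vectors for the tensor powers $T^{\otimes N}$, with $N$ constant. In our applications such vectors decode, without loss, into good vectors for $T$.

Scale $T$ so that the search finds no value above $1$. Suppose we know a unit vector $\phi$ with $\langle\phi,x^{\otimes N}\rangle=\rho^N$. Plugging $\phi$ into $T^{\otimes N}$ gives a 3-tensor. Traces of products of its slices give a new vector in a higher tensor power, for which $\rho$ has been multiplied by roughly $K/d^{1/6}$. Since $\rho$ cannot exceed $1$, we get $K\lesssim d^{1/6}$.

To reach $1/9$, we use recursive calls to show that $x^{\otimes N}$ has little mass in the subspaces that arise along the way.

Several ingredients are known. Inequality (2) below is the maximally entangled state trick [HW]. It plays the role of the coordinate-projection and random-function steps of [BKS]. The matrix $\sum_i M_i\otimes M_i$ appears in [Pi, HSS], and tensor networks are used for spectral algorithms in [MW]. Lemma 10 is the classical tensorization argument for hypercontractive norms [Be], read as an algorithm.

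## 2. Witnesses and tests

A *$t$-tensor* is a multilinear form $B$ on Euclidean spaces $V_1,\dots,V_t$, called its *legs*. We use the following quantities.

* $\|B\|$ is the maximum of $B(x_1,\dots,x_t)$ over unit vectors.
* $F(B)$ is the Frobenius norm.
* $g_i(B)$ is the operator norm of the flattening $V_i\to\bigotimes_{j\ne i}V_j$.
* $G(B)=(g_1(B)\cdots g_t(B))^{1/t}$.

Note that $\|B\|\le G(B)\le F(B)$.

For orthogonal projectors $P_i$, the *restriction* $B[P_1,\dots,P_t]$ is the tensor $B(P_1\,\cdot,\dots,P_t\,\cdot)$. Restricting does not increase any $g_i$. Also,
$$F(B[P,I,\dots,I])\le g_1(B)\sqrt{\operatorname{rank}P}.\tag{1}$$

An *$N$-th power* of $B$ is a legwise tensor product of $N$ copies of $B$, where the legs of each copy may first be permuted. It is again a $t$-tensor. We write $B^{\otimes N}$ when no legs are permuted.

A *witness* for $B$ is an $N$-th power $B'$ together with vectors $U_1,\dots,U_t$ of norm at most $1$ in its legs. Its *order* is $N$ and its *value* is $|B'(U_1,\dots,U_t)|^{1/N}$.

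Our main technical result holds for every tensor.

**Theorem 4.** Fix $t\ge4$ and $\varepsilon>0$. Given a $t$-tensor $B$ with legs of dimension at most $d$, one can find in time $d^{O(1)}$ a witness of order $O(1)$ and value $\Omega(d^{-\alpha_t-\varepsilon})\|B\|$.

### Tests

A *violation* is a witness of value greater than $1$. A *test* is an algorithm that takes $B$ and a bound $d$ on its leg dimensions, and runs in time $d^{O(1)}$. It either outputs a violation of order $O(1)$ or declares that $B$ *passes*.

A violation for any of the following tensors yields a violation for $B$.

* A power of $B$: a power of a power is a power.
* A restriction of $B$: apply the appropriate tensor products of the projectors to the $U_i$.
* The $(t-1)$-tensor $B(\phi,\cdot,\dots,\cdot)$, where $\|\phi\|\le1$: use a tensor power of $\phi$ in the first leg.

A test for $B$ may therefore run other tests on polynomially many tensors built by these operations, using powers of bounded order. It passes only if they all pass. **In each analysis below we assume that all these subsidiary tests pass.** Maximizers of $B$ are used only in the analysis.

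The simplest test is the following. Let $P_i$ have rank $D_i\ge1$, and view $U_i=P_i/\sqrt{D_i}$ as a unit vector in $V_i\otimes V_i$. Then
$$B^{\otimes2}(U_1,\dots,U_t)=F(B[P_1,\dots,P_t])^2\big/\sqrt{D_1\cdots D_t}.$$
So either this witness is a violation, or
$$F(B[P_1,\dots,P_t])\le(D_1\cdots D_t)^{1/4}.\tag{2}$$
We include the case $P_1=I,\dots,P_t=I$ in every test. Every passing tensor then satisfies
$$G(B)\le F(B)\le d^{t/4}.\tag{3}$$

### Admissible exponents

Fix $t$. Call $\theta\in[0,1]$ *$F$-admissible* if for every $\varepsilon>0$ there is a test such that, for all sufficiently large $d$, every passing nonzero $t$-tensor satisfies
$$\|B\|\le d^{\varepsilon}F(B)^\theta.$$
Define *$G$-admissible* in the same way, with $G(B)$ in place of $F(B)$.

The exponent $1$ is admissible. Admissibility is preserved when $\theta$ increases within $[0,1]$. This is clear if $F(B)\ge1$, and otherwise $\|B\|\le F(B)\le F(B)^\theta$. The same argument applies to $G$. By (3), changing $\theta$ by $\xi$ costs at most a factor $d^{t\xi/4}$, so the infimum of the admissible exponents is admissible.

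Let $\eta_t$ be the least $F$-admissible exponent and $\beta_t$ the least $G$-admissible exponent. We have $\eta_2=0$, because the top singular vectors of a matrix form a violation unless its norm is at most $1$. We will show that $\eta_4\le1/9$.

**Lemma 5 (splitting).** For each leg $i$ of $B$, one can compute at most $1+\log_2d$ nonzero orthogonal projectors summing to $I$, with the following property. Any restriction $B'$ of $B$ that uses one of them, $P$, on leg $i$ has
$$g_i(B')\le F(B)/\sqrt{\operatorname{rank}P}.$$

*Proof.* Take an orthonormal basis of $V_i$ consisting of singular vectors of the $i$-th flattening, with singular values $\sigma_1\ge\sigma_2\ge\cdots$. Group the indices into blocks $[2^k,2^{k+1})$. Such a block has at most $2^k$ elements, and $\sigma_{2^k}^2\le F(B)^2/2^k$. ∎

To *split* $B$ on a set of legs is to write it as the sum of the resulting restrictions, which we call *pieces*. For large $d$ there are at most $d^\varepsilon$ pieces.

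## 3. Relations that hold for every order

**Lemma 6.** For $t\ge3$, we have $\eta_t\le\frac{t-2}{t}\beta_t$.

*Proof.* Write $\eta=\eta_t$ and $\beta=\beta_t$, and assume $\eta>0$. Split $B$ on all legs. On every piece, run test (2), the $F$-test for $\eta$, and the $G$-test for $\beta$.

Let $R$ be the product of the ranks of the projectors of a piece $B'$. Lemma 5 gives $G(B')\le F(B)R^{-1/(2t)}$, and (2) gives $F(B')\le R^{1/4}$. Hence
$$\|B'\|\le d^\varepsilon\min\{F(B)^\beta R^{-\beta/(2t)},\ R^{\eta/4}\}.$$
Bound the minimum by the geometric mean with weights $w$ and $1-w$, where $w=t\eta/(t\eta+2\beta)$. The powers of $R$ cancel. Summing over the pieces gives $\|B\|\le d^{2\varepsilon}F(B)^{w\beta}$.

Thus $w\beta$ is $F$-admissible, so $\eta\le w\beta$. This rearranges to $t\eta\le(t-2)\beta$. ∎

Suppose all legs of a tensor $T$ are the same space $V$. An *eigenpair* of $T$ is a number $K>0$ and a unit vector $x$ such that
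$$T(y,x,\dots,x)=K\langle y,x\rangle\qquad\text{for all }y\in V.\tag{4}$$
In that case $(K^N,x^{\otimes N})$ is an eigenpair of $T^{\otimes N}$. Also, $g_1(T^{\otimes N})=g_1(T)^N$.

**Lemma 7.** To show that $\theta$ is $G$-admissible, it suffices to give, for every $\varepsilon>0$, a test for tensors $T$ with equal legs that has the following property for large $d$. If $T$ passes, every eigenpair of $T$ satisfies $K\le d^{2\varepsilon}g_1(T)^\theta$.

*Proof.* Given $B\neq0$, let $V=V_1\otimes\cdots\otimes V_t$. On product vectors $z_j=z_{j,1}\otimes\cdots\otimes z_{j,t}$, define
$$T(z_1,\dots,z_t)=\prod_{k=0}^{t-1}B(z_{1+k,1},\,z_{2+k,2},\,\dots,\,z_{t+k,t}),$$
with first indices taken modulo $t$. Up to reordering the factors within each leg, $T$ is a $t$-th power of $B$. Its first flattening is the tensor product of all $t$ flattenings of $B$, so $g_1(T)=G(B)^t$.

Let $x_1,\dots,x_t$ attain $\|B\|$. By optimality, contracting $B$ with all of them except $x_i$ gives $\|B\|x_i$. Hence $(\|B\|^t,\ x_1\otimes\cdots\otimes x_t)$ is an eigenpair of $T$.

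Run the given test on $T$ with dimension bound $d^t$. Taking $t$-th roots gives $\|B\|\le d^{2\varepsilon}G(B)^\theta$. ∎

**Lemma 8.** For $t\ge3$, we have $\beta_t\le\dfrac{1+(t-2)\eta_{t-1}}{t-1}$.

*Proof.* We use Lemma 7. Put $g=g_1(T)$ and $\eta=\eta_{t-1}$, and let $(K,x)$ be an eigenpair. Since $K\le g$, the required bound is trivial if $g\le1$. So assume $g>1$.

Let $S:V\to V^{\otimes(t-1)}$ be the first flattening of $T$ divided by $g$. It has norm $1$, and by (4),
$$\langle Sy,x^{\otimes(t-1)}\rangle=(K/g)\langle y,x\rangle.$$

Let $k=\lceil1/\varepsilon\rceil$ and $N=1+k(t-2)$. Start from a basis vector $e_j$ and apply $S$ to the first tensor factor $k$ times. This gives $\phi_j\in V^{\otimes N}$ with $\|\phi_j\|\le1$ and $\langle\phi_j,x^{\otimes N}\rangle=(K/g)^kx_j$.

For every $j$, run the $F$-test for $\eta$ on the $(t-1)$-tensor $C_j=T^{\otimes N}(\phi_j,\cdot,\dots,\cdot)$. Note that $F(C_j)\le g^N$.

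Some $j$ has $|x_j|\ge d^{-1/2}$. Evaluating $C_j$ at $x^{\otimes N}$ in every leg gives
$$K^N(K/g)^kd^{-1/2}\le\|C_j\|\le d^{\varepsilon N}g^{\eta N}.$$
Thus $K\le d^{2\varepsilon}g^{(k+\eta N)/(k+N)}$. Finally,
$$\frac{k+\eta N}{k+N}=\eta+(1-\eta)\frac{k}{k+N}\le\eta+\frac{1-\eta}{t-1}=\frac{1+(t-2)\eta}{t-1}.\qquad∎$$

Starting from $\eta_2=0$, Lemmas 6 and 8 give
$$\beta_3\le\tfrac12,\qquad\eta_3\le\tfrac16,\qquad\beta_4\le\tfrac49.\tag{5}$$

## 4. Order four

**Proposition 9.** We have $\beta_4\le2/9$, and hence $\eta_4\le1/9$.

*Proof.* Put $\beta=\beta_4$. By Lemma 6, the exponent $\beta/2$ is $F$-admissible. We show that
$$\beta'=\tfrac1{18}+\tfrac34\beta$$
is $G$-admissible. Minimality then gives $\beta\le\beta'$, that is, $\beta\le2/9$.

We use Lemma 7. Let $T$ be a 4-tensor on $V$ with $\dim V\le d$. Let $g=g_1(T)$, and let $(K,x)$ be an eigenpair. For a bounded integer $N$, write
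$$\mathbf T=T^{\otimes N},\quad X=x^{\otimes N},\quad\mathbf K=K^N,\quad\mathbf g=g^N,\quad L=d^{\varepsilon N},\quad r=L\,\mathbf g^{\beta}/\mathbf K.$$
A subsidiary test on a tensor with legs $V^{\otimes N}$ has slack $L$. For large $d$, splitting such a tensor produces at most $L$ pieces.

For a nonzero projector $P$ on $V^{\otimes N}$, put
$$\delta(P)=\operatorname{rank}(P)/\mathbf g^2,\qquad \mathbf T_P=\mathbf T[P,I,I,I].$$

**Step 1: a first bound on $\|PX\|$.** Given $P$, run the $F$-test for $\beta/2$ on $\mathbf T_P$. By (1), we have $F(\mathbf T_P)\le\mathbf g^2\delta(P)^{1/2}$.

In bounding $\|PX\|$ we may assume $PX\ne0$. Put $y=PX/\|PX\|$. Then (4) gives
$$\mathbf K\|PX\|=\mathbf T_P(y,X,X,X).\tag{6}$$
The right side is at most $\|\mathbf T_P\|\le L\,\mathbf g^\beta\delta(P)^{\beta/4}$. So $\|PX\|\le r\,\delta(P)^{\beta/4}$. Since also $\|PX\|\le1$,
$$\|PX\|\le r^{1/2}\delta(P)^{\beta/8}.\tag{7}$$

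**Step 2: a bound with faster decay in the rank.** Given $P$, split $\mathbf T_P$ on legs $2,3,4$. For each piece $B'=\mathbf T[P,P_2,P_3,P_4]$, run the $G$-test for $\beta$ on $B'$, and run Step 1 on each of $P_2,P_3,P_4$. This makes sense because all legs are the same space.

We have $g_1(B')\le\mathbf g$. By Lemma 5 and (1), we have $g_j(B')\le\mathbf g\,(\delta(P)/\delta(P_j))^{1/2}$ for $j=2,3,4$. Therefore
$$\|B'\|\le L\,G(B')^\beta\le L\,\mathbf g^\beta\,\delta(P)^{3\beta/8}\prod_{j=2}^4\delta(P_j)^{-\beta/8}.$$
Applying (7) to each $P_j$ cancels the last product:
$$|B'(y,X,X,X)|\le\|B'\|\prod_{j=2}^4\|P_jX\|\le L\,\mathbf g^\beta r^{3/2}\delta(P)^{3\beta/8}.$$
Summing over the pieces and using (6) gives
$$\|PX\|\le L\,r^{5/2}\,\delta(P)^{3\beta/8}.\tag{8}$$

**Step 3: plugging in a vector.** Suppose we are given a unit vector $\phi\in V^{\otimes N}$. Let $C=\mathbf T(\phi,\cdot,\cdot,\cdot)$. Then
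$$F(C)\le\mathbf g,\qquad C(X,X,X)=\mathbf K\langle\phi,X\rangle.$$
Split $C$ on all three legs, and run Step 2 on every projector that occurs.

Consider a piece $C'$. Name its legs $a,b,c$ so that the ranks of their projectors $P_a,P_b,P_c$ satisfy $D_c\le D_a,D_b$. Let $M(z)$ be the matrix on legs $a,b$ obtained by plugging $z$ into leg $c$ of $C'$. For the standard basis $(e_i)$ of $V^{\otimes N}$, define
$$M_i=M(e_i),\qquad E=\sum_iM_i\otimes M_i,\qquad h=\|E\|^{1/2},\qquad\delta=\sqrt{\delta(P_a)\delta(P_b)}.$$

We bound $h$ in two ways. First, write $E=\sum_i(M_i\otimes I)(I\otimes M_i)$. The operator Cauchy–Schwarz inequality and Lemma 5 give
$$h^2\le\Big\|\sum_iM_iM_i^{\top}\Big\|^{1/2}\Big\|\sum_iM_i^{\top}M_i\Big\|^{1/2}=g_a(C')\,g_b(C')\le\frac{\mathbf g^2}{\sqrt{D_aD_b}}=\frac1\delta.$$

Second, let $U_a,U_b$ be top left and right singular vectors of $E$. Then
$$C'^{\otimes2}\big(U_a,\,U_b,\,P_c/\sqrt{D_c}\big)=h^2/\sqrt{D_c}.$$
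Our test checks this witness. If it is not a violation, then
$$h^2\le\sqrt{D_c}\le(D_aD_b)^{1/4}=\mathbf g\,\delta^{1/2}.$$

Together these bounds give
$$h\,\delta^{3\beta/4}\le\min\{\delta^{3\beta/4-1/2},\ \mathbf g^{1/2}\delta^{3\beta/4+1/4}\}\le\mathbf g^{1/3-\beta/2}.\tag{9}$$
For the last inequality, the first term decreases in $\delta$ because $\beta\le4/9$ by (5). The second term increases in $\delta$. Both equal $\mathbf g^{1/3-\beta/2}$ at $\delta=\mathbf g^{-2/3}$.

Now suppose $\langle\phi,X\rangle\ne0$. Some piece has $|C'(X,X,X)|\ge\mathbf K|\langle\phi,X\rangle|/L$. For this piece $M(X)\ne0$. Its $h$ is positive, because the sums of squares $\sum_i(M_i)_{jk}^2$ are entries of $E$. By (8),
$$\frac{\mathbf K|\langle\phi,X\rangle|}{L}\le\|M(X)\|\,\|P_aX\|\,\|P_bX\|\le\|M(X)\|\,L^2r^5\delta^{3\beta/4}.$$
Combining this with (9) and the definition of $r$ gives
$$\frac{\|M(X)\|}{h}\ge\frac{\mathbf K\,|\langle\phi,X\rangle|}{L^3r^5\,\mathbf g^{1/3-\beta/2}}=Q^N|\langle\phi,X\rangle|,\qquad\text{where}\quad Q=\frac{K^6}{d^{8\varepsilon}\,g^{1/3+9\beta/2}}.\tag{10}$$
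Note that $Q$ does not depend on $N$.

**Step 4: producing a new vector.** Fix an even integer $m\ge1/\varepsilon$. For every piece in Step 3, form the vector $Z\in(V^{\otimes N})^{\otimes m}$ with entries
$$Z_{i_1,\dots,i_m}=\operatorname{tr}\big(M_{i_1}M_{i_2}^\top\cdots M_{i_{m-1}}M_{i_m}^\top\big).$$
If $Z\ne0$, call $Z/\|Z\|$ a *child* of $\phi$. By multilinearity,
$$\langle Z,X^{\otimes m}\rangle=\operatorname{tr}\big[(M(X)M(X)^\top)^{m/2}\big]\ge\|M(X)\|^m.$$
Using $(\operatorname{tr}Y)^2=\operatorname{tr}(Y\otimes Y)$,
$$\|Z\|^2=\operatorname{tr}\big[(EE^\top)^{m/2}\big]\le d^{2N}h^{2m}.$$

For a unit vector $\psi\in V^{\otimes\ell}$, define $\rho(\psi)=|\langle\psi,x^{\otimes\ell}\rangle|^{1/\ell}$, which is at most $1$. The piece satisfying (10) yields a child $\phi'$ with
$$\langle\phi',X^{\otimes m}\rangle\ge d^{-N}\big(Q^N|\langle\phi,X\rangle|\big)^m.$$
Taking $(Nm)$-th roots gives
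$$\rho(\phi')\ge d^{-1/m}\,Q\,\rho(\phi).\tag{11}$$

**Step 5: the test.** Start with all basis vectors of $V$, so that $N=1$. For $m$ rounds, replace every current vector by all its children, running the tests of Steps 1–3 along the way.

This procedure does not use $x$ or $K$. We always have $N\le m^m$, and each vector has polylogarithmically many children. The procedure therefore runs in polynomial time, and any violation it finds has bounded order.

Suppose $T$ passes. Some basis vector has $\rho\ge d^{-1/2}$. Applying (11) $m$ times gives
$$1\ge d^{-1/2}\big(d^{-1/m}Q\big)^m,$$
so $Q\le d^{3/(2m)}\le d^{2\varepsilon}$. By the definition of $Q$, this means $K^6\le d^{10\varepsilon}g^{1/3+9\beta/2}$. Hence $K\le d^{2\varepsilon}g^{\beta'}$, as Lemma 7 requires. ∎

The use of least exponents is only for brevity. The proofs of Lemma 6, Lemma 8 and Proposition 9 explicitly turn given tests into new ones. Iterating them finitely often, with small enough slack, reaches the stated exponents to any fixed accuracy.

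### Proof of Theorem 4

Put $u_t=t(t-1)^2\eta_t$. Lemmas 6 and 8 give $u_t\le u_{t-1}+(t-1)(t-2)$, and Proposition 9 gives $u_4\le4$. By induction,
$$u_t\le\tfrac13t(t-1)(t-2)-4,$$
which says that $t\eta_t/4\le\alpha_t$. By (3), there is therefore a test for which passing implies $\|B\|\le d^{\alpha_t+\varepsilon}$. If $d$ is small, we replace it by a large constant.

Assume $B\ne0$, and let $\gamma_0$ be the largest absolute value of an entry of $B$. That entry gives a witness of value $\gamma_0$. Test $B/\gamma$ for $\gamma=\gamma_0,2\gamma_0,4\gamma_0,\dots$ until it passes. Every witness for $B$ has value at most $F(B)\le d^{t/2}\gamma_0$, so this takes $O(\log d)$ steps.

At the end we hold a witness for $B$ of value at least $\gamma/2$, and we know that $\|B\|\le\gamma\,d^{\alpha_t+\varepsilon}$. ∎

## 5. Decoding witnesses

For a general tensor, the value of a witness can exceed $\|B\|$. For the two classes we need, a witness can be converted into an ordinary solution that is at least as good. In the next two lemmas all norms use the counting measure.

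**Lemma 10.** Let $A\in\mathbb R^{n\times d}$, let $q\ge2$, and let $U\in(\mathbb R^d)^{\otimes N}$. In time $(nd)^{O(N)}$ one can find a unit vector $z$ with
$$\|A^{\otimes N}U\|_q\le\|Az\|_q^N\,\|U\|_2.$$

*Proof.* We use induction on $N$. The cases $N=1$ and $U=0$ are trivial.

Write $U=\sum_je_j\otimes U^{j}$, and put $Y^j=A^{\otimes(N-1)}U^j$. For $\omega\in[n]^{N-1}$, let $z_\omega=(Y^j_\omega)_{j\le d}\in\mathbb R^d$. The candidates for $z$ are the normalizations of the nonzero $z_\omega$, together with the vectors obtained recursively from the $U^j$. Let $\gamma$ be the largest value of $\|Az\|_q$ among the candidates. Then
$$\|A^{\otimes N}U\|_q^2=\Big(\sum_\omega\|Az_\omega\|_q^q\Big)^{2/q}\le\gamma^2\Big(\sum_\omega\Big(\sum_j(Y^j_\omega)^2\Big)^{q/2}\Big)^{2/q}\le\gamma^2\sum_j\|Y^j\|_q^2,$$
where the last step is the triangle inequality in $\ell_{q/2}$. By induction, the right side is at most $\gamma^{2N}\sum_j\|U^j\|_2^2=\gamma^{2N}\|U\|_2^2$. ∎

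**Lemma 11.** Let $B$ have nonnegative entries. From a witness of order $N$ and value $\Gamma$, one can find in time $d^{O(tN)}$ nonnegative unit vectors $u_i$ with $B(u_1,\dots,u_t)\ge\Gamma$.

*Proof.* Taking absolute values entrywise, we may assume the $U_i$ are nonnegative. Write the power as $B_1\otimes\cdots\otimes B_N$, where each $B_k$ is a permuted copy of $B$. We construct by induction a list of nonnegative unit $t$-tuples whose best value $\gamma$ for $B$ satisfies
$$(B_1\otimes\cdots\otimes B_N)(U_1,\dots,U_t)\le\gamma^N\prod_i\|U_i\|_2.$$
This is trivial if $N=1$ or some $U_i=0$.

Otherwise write $U_i=\sum_je_j\otimes U_i^j$, and let $w_i=(\|U_i^j\|_2)_j$. Then $\|w_i\|_2=\|U_i\|_2$. Take the union of the lists for all tuples $(U_1^{j_1},\dots,U_t^{j_t})$. Add the normalized tuple $(w_1,\dots,w_t)$, undoing the permutation of $B_1$.

Since $B_1$ is nonnegative, the induction hypothesis bounds the left side by
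$$\gamma^{N-1}B_1(w_1,\dots,w_t)\le\gamma^N\prod_i\|U_i\|_2.\qquad∎$$

**Proof of Theorem 2.** Let $B(z_1,\dots,z_q)=\sum_{\omega\le n}\prod_i(Az_i)_\omega$. Since $q$ is even, $\|B\|\ge\|A\|_{2\to q}^q$. The tensor $B$ is symmetric, so its only $N$-th power is $B^{\otimes N}$.

Take the witness given by Theorem 4, and call its value $\Gamma$. Hölder's inequality gives $\Gamma^N\le\prod_i\|A^{\otimes N}U_i\|_q$. Apply Lemma 10 to each $U_i$ and keep the best vector $z$. It satisfies
$$\|Az\|_q^q\ge\Gamma\ge\Omega(d^{-\alpha_q-\varepsilon})\|A\|_{2\to q}^q.\qquad∎$$

**Proof of Theorem 1.** Let the columns of $A$ be an orthonormal basis of $W$. Then $s(Az)=n\|Az\|_4^4$ for unit $z$. So the first claim is Theorem 2 with $q=4$ and $\varepsilon/4$ in place of $\varepsilon$.

For the second claim, use expectation norms and let $w=\Pi f$. Two applications of Hölder's inequality give
$$\|w\|_2^2=\langle w,f\rangle\le\|w\|_4\|f\|_{4/3}\le\mu^{1/4}\|w\|_4\|f\|_2.$$
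Hence $s(w)\ge\|w\|_2^4/(\mu\|f\|_2^4)\ge\tau^2/\mu$. ∎

**Proof of Theorem 3.** Let $B$ be the symmetric tensor of the form $p$. It is nonnegative, and the maximum of $p$ on the sphere is at most $\|B\|$.

For $t\ge4$, Theorem 4 and Lemma 11 give nonnegative unit vectors with $B(u_1,\dots,u_t)\ge\Omega(d^{-\alpha_t-\varepsilon})\|B\|$. Their sum $u$ has $\|u\|_2\le t$, and nonnegativity gives $p(u)\ge B(u_1,\dots,u_t)$. Output $u/\|u\|_2$.

For $t=3$, apply Theorem 4 and Lemma 11 to the nonnegative 4-tensor $\langle B(z_1,z_2,\cdot),B(z_3,z_4,\cdot)\rangle$, whose norm is $\|B\|^2$. By Cauchy–Schwarz, one of the two resulting pairs, say $(u_1,u_2)$, has $\|B(u_1,u_2,\cdot)\|_2\ge\Omega(d^{-1/18-\varepsilon})\|B\|$. Let $u_3$ be the normalization of $B(u_1,u_2,\cdot)$, and finish as before. ∎

## 6. Small-set expansion

Consider a regular graph. The *expansion* of a vertex set is the probability that one random-walk step from a uniformly random vertex of the set leaves the set. Let $W_\lambda$ be the span of the eigenvectors of the random-walk matrix with eigenvalue at least $\lambda$.

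We use the following result of [BBHKSZ, Theorem 2.4], in the algorithmic form given in [BKS, Theorem D.1]:

> For each $\lambda\in(0,1)$ there is $c_\lambda>0$ such that, given $v\in W_\lambda$ with $s(v)>16/\delta^2$, one can find in polynomial time a set of measure at most $\delta$ and expansion at most $1-c_\lambda$.

**Corollary 12.** Fix $\varepsilon>0$, $\lambda\in(0,1)$ and $0\le\kappa<1-\lambda$, and let $d=\dim W_\lambda$. Suppose the graph has a nonempty set of measure at most $\mu/d^{1/9+\varepsilon}$ and expansion at most $\kappa$. Then one can find in polynomial time a set of measure $O(\sqrt\mu)$ and expansion at most $1-c_\lambda$.

*Proof.* Let $f$ be the indicator of the set, and let $\tau$ be the fraction of $\|f\|_2^2$ that lies in $W_\lambda$. Then $1-\kappa\le\tau+\lambda(1-\tau)$, so $\tau\ge1-\kappa/(1-\lambda)>0$. Theorem 1 finds $v\in W_\lambda$ with $s(v)=\Omega(1/\mu)$. Apply the quoted result with $\delta=O(\sqrt\mu)$. ∎

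The corresponding result of [BKS, Corollary 1.6] requires measure at most $\mu/d^{1/3}$.

## References

* [BBHKSZ] B. Barak, F. Brandão, A. Harrow, J. Kelner, D. Steurer, Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. STOC 2012.
* [Be] W. Beckner. Inequalities in Fourier analysis. *Annals of Mathematics* 102, 1975.
* [BGGLT] V. Bhattiprolu, M. Ghosh, V. Guruswami, E. Lee, M. Tulsiani. Weak decoupling, polynomial folds, and approximate optimization over the sphere. FOCS 2017. arXiv:1611.05998.
* [BKS] B. Barak, J. Kelner, D. Steurer. Rounding sum-of-squares relaxations. STOC 2014. arXiv:1312.6652.
* [GMU] L. Guth, D. Maldague, J. Urschel. Estimating the matrix $p\to q$ norm. 2025.
* [HSS] S. Hopkins, J. Shi, D. Steurer. Tensor principal component analysis via sum-of-squares proofs. COLT 2015.
* [HT] S. Hopkins, S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303, 2026.
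* [HW] P. Hayden, A. Winter. Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$. *Communications in Mathematical Physics* 284, 2008.
* [JWX] F. G. Jeronimo, P. Wu, H. Xu. An argmax principle for sum-of-squares relaxations on the sphere. arXiv:2608.02594, 2026.
* [MW] A. Moitra, A. Wein. Spectral methods from tensor networks. STOC 2019.
* [Pi] G. Pisier. The operator Hilbert space OH, complex interpolation and tensor norms. *Memoirs of the AMS* 122, 1996.
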